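\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\wt}{\widetilde}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
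\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The sharp exponent in Taylor's conjecture]{The sharp resistivity exponent in
Taylor's conjecture for 3D magnetohydrodynamic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taylor's conjecture asserts that ideal limits of Leray--Hopf solutions to the MHD
equations conserve the magnetic helicity. We study it for viscosity
$(-\Delta)^{\al_1}$ and resistivity $(-\Delta)^{\al_2}$. For every $\al_1$ below a
small absolute constant, we prove that the conjecture holds if and only if
$\al_2\ge3/4$. When $\al_2<3/4$, we construct unforced Leray--Hopf solutions whose
magnetic field stays close to any given smooth nowhere vanishing field, with bounds
uniform in the viscosity and resistivity. Their strong ideal limits approximate any
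prescribed helicity profile. The main new tool is a cascade of local flows which steers
the magnetic field exactly, at a small cost in $L^2_tH^\sigma_x$ for any $\sigma<3/4$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Convex integration has produced weak solutions of the Euler equations \cite{DS09} and
of the Navier--Stokes equations \cite{BV19} which violate the expected balance laws. A
basic question is which of these phenomena survive once the energy inequality is
imposed. We study this question for the magnetohydrodynamic (MHD) system on
$\T^3=(\R/2\pi\mathbb Z)^3$,
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_tu+\nu_1(-\Delta)^{\al_1}u+\div(u\otimes u-B\otimes B)+\na p=0,\\
&\p_tB+\nu_2(-\Delta)^{\al_2}B=\curl(u\times B),\\
&\div u=\div B=0,
\end{aligned}\right.
\end{equation}
where $\al_i\in(0,5/4)$ and $\nu_i\ge0$. The case $\nu_1=\nu_2=0$ is the ideal MHD
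system. Its smooth solutions conserve the energy and the magnetic helicity,
\[
\cE(t)=\frac12\int_{\T^3}|u|^2+|B|^2\,dx,\qquad
\cH(t)=\int_{\T^3}A\cdot B\,dx,\quad A=\curl(-\Delta)^{-1}B.
\]

Taylor \cite{Tay74} predicted that the helicity, unlike the energy, is conserved in the
limit of vanishing resistivity. For $\al_1=\al_2=1$, Faraco--Lindberg \cite{FL20} proved
this for all weak limits of Leray--Hopf solutions.

For the ideal system itself, the helicity is conserved in $L^3_{t,x}$ \cite{KL07}.
Beekie--Buckmaster--Vicol \cite{BBV20} found finite energy solutions with non-constant
helicity, and Faraco--Lindberg--Sz\'ekelyhidi \cite{FLS24} showed that the exponent $3$
is sharp. H\"older continuous solutions which conserve a nonzero helicity but not the
energy were built by Enciso--Pe\~nafiel-Tom\'as--Peralta-Salas \cite{EPP25} and, up to
the Onsager exponent, by Giardi--Sz\'ekelyhidi \cite{GS26}.

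The work closest to ours is that of Li--Zeng--Zhang \cite{LZZ22}. For all
$\al_i<5/4$ they proved the non-uniqueness of weak solutions to \eqref{mhd}, and they
obtained the solutions of \cite{BBV20} as vanishing viscosity and resistivity limits.
Thus Taylor's conjecture fails along general weak solutions. Their solutions, as well as
the later ones in \cite{LZZ24,MY22,CZZ25}, are not constructed in the Leray--Hopf class.
Non-unique Leray--Hopf solutions with $B=0$ are known for small $\al_1$
\cite{CDR18,DR19} and, more recently, for $\al_1=1$ \cite{HWY25,HQSZ26}, but they carry
no magnetic helicity.

These results leave open whether the energy inequality is enough to protect the
helicity. We show that it is not, and that the deciding resistivity exponent is $3/4$.

\medskip\noindent{\bf Notations.}
We write $L=(-\Delta)^{\al_2}$ and $[f]_n=\|\na^nf\|_{L^\infty}$. The norm $\|f\|_s$ is
that of $W^{s,\infty}$ for integer $s$, and the H\"older norm otherwise. Norms act in $x$
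unless stated otherwise. Balls are denoted by $\cB(y,r)$, and $\cB_r=\cB(0,r)$. The
operator $\cR$ is the inverse divergence of \cite{DS13}. It is a homogeneous Fourier
multiplier of order $-1$ with values in symmetric matrices, and $\div\cR f=f$ for
mean-free $f$. In the constructions $\nu_1,\nu_2\in[0,1]$, and no constant depends on them.

\subsection{Formulation of main results}

\begin{definition}
A \emph{Leray--Hopf solution} is a mean-free distributional solution
$(u,B)\in C_w([0,T];L^2)$ of \eqref{mhd} such that
\begin{equation}\label{ei}
\cE(t)+\int_{t_0}^t\nu_1\|u\|_{\dot H^{\al_1}}^2+\nu_2\|B\|_{\dot H^{\al_2}}^2\,ds\le\cE(t_0)
\end{equation}
for $t_0=0$ and almost every $t_0>0$, and all $t>t_0$. A \emph{weak ideal limit} is a
weak-$*$ limit in $L^\infty_tL^2_x$ of Leray--Hopf solutions with bounded initial
energies, along positive $\nu_1,\nu_2\to0$. \emph{Taylor's conjecture} for
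$(\al_1,\al_2)$ states that every weak ideal limit has constant helicity.
\end{definition}

\begin{theorem}[Sharp threshold]\label{Tmain}
There is an absolute constant $\al_*>0$ such that, for $\al_1\in(0,\al_*]$ and
$\al_2\in(0,5/4)$, Taylor's conjecture holds if and only if $\al_2\ge3/4$.
\end{theorem}

The rigid half is a direct adaptation of \cite{FL20}.

\begin{theorem}[Rigidity]\label{Trigid}
Let $\nu_1,\nu_2>0$, and assume that $\al_2\ge3/4$ or $\al_1+\al_2\ge3/2$. Then every
Leray--Hopf solution satisfies
\begin{equation}\label{bal}
\cH(t)=\cH(0)-2\nu_2\int_0^t\langle A,LB\rangle\,ds,
\end{equation}
and Taylor's conjecture holds.
\end{theorem}

The flexible half is the main contribution of this paper.

\begin{theorem}[Flexibility]\label{Tflex}
Let $0<\al_1\le\al_*$ and $0<\al_2\le\sigma<3/4$. Let $\wt B$ be a smooth,
divergence-free, mean-free and nowhere vanishing field on $[0,T]\times\T^3$, and let
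$\ve_*>0$. Then there are $\nu_*,M>0$ such that for all $\nu_1,\nu_2\in[0,\nu_*]$ there
is a pair $(u,B)$ with the following properties.
\begin{enumerate}[(i)]
\item Energy inequality: $(u,B)$ is a Leray--Hopf solution of \eqref{mhd}.
\item Uniform regularity: with $X=H^{\al_*}\times H^\sigma$, one has
$\|(u,B)(0)\|_X+\|(u,B)\|_{L^2_tX}\le M$.
\item Small deviation: $\|B(t)-\wt B(t)\|_{L^2}\le\ve_*$ for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cor}
Let $0<\al_1\le\al_*$ and $0<\al_2<3/4$.
\begin{enumerate}[(i)]
\item Let $h\in C([0,T])$ and $\ve_*>0$. Every sequence $(\nu_1,\nu_2)\to0$ has a
subsequence along which there are Leray--Hopf solutions that converge strongly in
$L^2_{t,x}$, with data converging strongly in $L^2$. The limit solves the ideal MHD
system, satisfies its energy inequality, and obeys $\sup_t|\cH(t)-h(t)|\le\ve_*$.
\item For any fixed $\nu_1,\nu_2>0$ there are, on some time interval, two Leray--Hopf
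solutions with the same data and different helicities, both of which violate \eqref{bal}.
\end{enumerate}
\end{corollary}

\begin{remark}
(i) The results include the symmetric case $\al_1=\al_2\le\al_*$, $\nu_1=\nu_2$. In
Theorem \ref{Tflex} the range of $\sigma$ is optimal, because
$B\in L^2_tH^{3/4}_x$ forces \eqref{bal}.

(ii) Our constant $\al_*$ is extremely small. We do not settle the range
$\al_2<3/4$, $\al_*<\al_1<3/2-\al_2$. We also do not claim that every weak solution of
the ideal system is a limit of Leray--Hopf solutions.
\end{remark}

\subsection{Outline of the proof}

We relax only the momentum equation:
\begin{equation}\label{rel}
\left\{\begin{aligned}
&\p_tu+\nu_1(-\Delta)^{\al_1}u+\div(u\otimes u-B\otimes B+R)+\na p=0,\\
&\p_tB+\nu_2LB=\curl(u\times B).
\end{aligned}\right.
\end{equation}
Here $u,B$ are divergence-free and mean-free, and $R$ is symmetric and positive definite.
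The total energy is $\cE_R=\cE+\frac12\int\tr R\,dx$. We fix $\sigma$ as in Theorem
\ref{Tflex}, and
\begin{equation}\label{par}
n_0=10^4,\qquad m=10^{11},\qquad\vt=\tfrac1{80},\qquad
\max\{\tfrac{12}5,1+2\sigma\}<\gamma<\tfrac52.
\end{equation}

A \emph{$\la$-block} is a solution of \eqref{rel} on a compact time interval $I$, with
$|I|\ge\la^{-10}$, such that
\begin{equation}\label{block}
\begin{gathered}
|\p_{t,x}^nu|\le\la^{n+1}\ \ (n\le2m),\qquad[B]_n\le\la^{n+1}\ \ (n\le m+1),\qquad
|B|\ge\la^{-1},\\
|R|+|\p_{t,x}R|\le\la,\qquad R\ge\la^{-1}\Id.
\end{gathered}
\end{equation}
For an absolute constant $\kappa>0$, its \emph{cost} is
\[
\mu(I)=\cN(I)+\la^\kappa\int_I\!\int\tr R,\qquad
\cN(I)=\int_I\|u\|_{H^{\al_*}}^2+\|B\|_{H^\sigma}^2\,dt.
\]
A \emph{subsolution} is a weak solution of \eqref{rel}, with $u,B\in C_wL^2$ and
$R\in L^\infty_tL^1_x$, whose time interval is divided, up to a null set, into countably
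many blocks. Each block has its own parameter.

\begin{theorem}[Main iteration]\label{Titer}
There are absolute constants $\kappa,\al_*\in(0,1/200)$ such that the following holds for
$\al_1\le\al_*$ and $\la\ge\la_0(\al_1,\al_2,\sigma)$. For every $\la$-block $(u,B,R)$ on
$I$ there is a subsolution $(u',B',R')$ on $I$ with the same values of $(u,B)$ at both
endpoints and the same total energy at almost every time. Its blocks $J$ have parameters
at least $\la^3$, and
\[
R'\ge\tfrac18\la^{-2}\Id,\qquad\sup_I\|B'-B\|_{L^2}\le\la^{-1},\qquad
\sum_J\mu(J)\le\mu(I).
\]
\end{theorem}

As in \cite{CDR18,DR19}, the energy inequality will follow by making the total energy
decrease faster than the dissipation requires.

\subsection{New ingredients of proof}

(i) \emph{The magnetic cascade.} Suppose that we want to add a given small field to an
almost uniform one. A smooth displacement of the fluid does this, except for a remainder
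which we can place on three thin slabs transversal to the field lines. We then squeeze
the field lines together near the slabs, so that the field grows by a factor $K$. There
the remainder splits into about $(Kr^2)^{-2}$ problems of the original type, at a scale
smaller by a factor $r$. We solve them one after another and undo the squeezing.

Each of them is given a fraction $r^\gamma$ of the time. The kinetic energy stays bounded
if $\gamma\le5/2$, while the cost in $L^2_tH^\sigma_x$ is multiplied by
\[
(Kr^2)^{-2}\cdot K^2r^{3-2\sigma}\cdot r^\gamma=r^{\gamma-1-2\sigma}.
\]
This is the origin of the exponent $3/4$. The use of a flow that is later undone is
borrowed from control theory, see \cite{Cor96} and, for MHD, \cite{KO24}. Here, however,
no source is left in the induction equation at the end.

(ii) \emph{Exact induction with nonlocal resistivity.} We remove the Reynolds stress one
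eigenvalue at a time, in the manner of Nash \cite{Nash54}, using travelling waves as in
\cite{DS09}. Their phases are constant along the field lines, so they barely disturb
$B$. The idea of keeping the induction equation exact during convex integration comes
from \cite{EPP25,GS26}, where $B$ is transported by diffeomorphisms. This is not
available with resistivity. Instead we solve the equation to high order and let the
cascade remove what is left.

\medskip
Section \ref{Slin} contains linear estimates. The cascade is built in Section
\ref{Scas} and applied on the whole torus in Section \ref{Scor}. Theorem \ref{Titer} is
proved in Section \ref{Svel}, and the main results in Section \ref{Smain}.

\section{Linear estimates}\label{Slin}

Rescaling will enlarge the torus. The constants in this section are uniform on all large
cubic tori. Let $V$ be divergence-free and $\delta\in[0,1]$. If
$\p_tf+\delta Lf+V\cdot\na f-f\cdot\na V=G$, then
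\begin{equation}\label{mp}
\frac d{dt}[f]_n\le(n+1)[V]_1[f]_n
+C_n\sum_{j<n}\big\||\na^{n+1-j}V|\,|\na^jf|\big\|_{L^\infty}+[G]_n
\end{equation}
in the integrated sense, where $\na V$ is measured in the operator norm. To see this,
differentiate the equation and use $h\cdot Lh\ge\frac12L|h|^2$ and the maximum principle.
The solution operator is also bounded on $H^1$, by the energy method, and on H\"older
spaces, by interpolation. We will often use $[Lf]_0\lesssim\|f\|_2$.

\begin{lemma}[Far field]\label{Lfar}
Assume $\|V\|_{2m}\le1$ for $t\in[0,1]$. Let $F$ be a vector measure of mass $M$ on
$[0,1]\times\cB_s$, and let $f$ solve $\p_tf+\delta Lf=\curl(V\times f+F)$ with $f=0$ for
$t<0$. Then for each $t\le1$ we have $f=f^{\rm near}+f^{\rm far}$, where both parts are
divergence-free and
\[
\supp f^{\rm near}\subset\cB_{s+3},\qquad\|f^{\rm far}\|_{H^{m+3}}\le C_s\delta^{1/2}M.
\]
\end{lemma}

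\begin{proof}
By approximation we may take $F$ smooth. Then $f=\curl a$, where
$\p_ta+V\cdot\na a+(\na V)^\top a+\delta La=F$. Thus
$\|a\|_{H^{-2}}\lesssim\|a\|_{L^1}\lesssim M$.

Let $\psi_0=1$. For $1\le j\le m+7$ choose cut-offs $\psi_j$ which vanish on $\cB_{s+1}$
and equal $1$ outside $\cB_{s+2}$, with $\psi_{j-1}=1$ near $\supp\psi_j$. Transport them
by $V$. Then $\psi_ja$ solves the same equation as $a$, with source $\delta[L,\psi_j]a$.
The commutator has order $2\al_2-1$, and
$[L,\psi_j](1-\psi_{j-1})=-\psi_jL(1-\psi_{j-1})$ involves only the smooth part of the
kernel of $L$. The energy estimate in $H^{j-2-\al_2}$ therefore gives
\[
\sup_t\|\psi_ja\|_{H^{j-2-\al_2}}^2+\delta\int_0^1\|\psi_ja\|_{H^{j-2}}^2
\lesssim\delta\int_0^1\|\psi_{j-1}a\|_{H^{j-3}}^2+\delta M^2.
\]
By induction both sides are $\lesssim\delta M^2$. Take $f^{\rm far}=\curl(\psi_{m+7}a)$.
\end{proof}

The Bogovski\u\i-type operators of \cite[Section 3]{CM10} preserve supports in a ball
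and are pseudodifferential of order $-1$. This gives the following.

\begin{lemma}\label{Lpot}
A divergence-free field $f$ supported in $\cB_s$ equals $\curl a$, where $a$ is supported
in $\cB_s$, $\|a\|_n\le C_{s,n}\|f\|_n$ for all $n\ge0$, and
$\|a\|_{m+1/2}\le C_s\|f\|_{m-1/2}$.
\end{lemma}

\section{The magnetic cascade}\label{Scas}

\subsection{The squeezing flow}

Let $\mathbf n_0=e_3$ and $\mathbf n_i=e_3+e_i/100$ for $i=1,2$. These vectors form a
basis, and $\mathbf n_i\cdot e_3=1$. The trace-free maps
\[
S_ix=\tfrac32(\mathbf n_i\cdot x)e_3-\tfrac12x
\]
have norm at most $1.015$. For $K\ge1$, the map $M_i=\exp(S_i\log K)$ multiplies
$x'=(x_1,x_2)$ by $K^{-1/2}$ and $\mathbf n_i\cdot x$ by $K$. In particular
\begin{equation}\label{Mi}
M_ie_3=Ke_3,\qquad|M_i|\le CK,\qquad|M_i^{-1}|\le CK^{1/2}.
\end{equation}
Choose a logarithmic cut-off $\chi$, equal to $1$ on $\cB_5$ and supported in some
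$\cB_{\rho_1}$, with $|x||\na\chi|+|x|^2|\na^2\chi|$ small. Then
$Y_i=\frac13\curl(\chi\,S_ix\times x)$ equals $S_ix$ on $\cB_5$ and satisfies
$[Y_i]_1\le21/20$. Set
\[
z_i=3i\rho_1e_3,\qquad Y=\sum_{i=0}^2Y_i(\cdot-z_i),\qquad\rho=7\rho_1+20.
\]
The three summands have disjoint supports in $\cB_{7\rho_1}$.

\subsection{Local insertion of a magnetic field}

Let $U$ be a divergence-free background velocity, and let $\Theta,\ell_0>0$ satisfy
\begin{equation}\label{U}
[U]_n\le\ell_0^{-n-1/2}\quad(n\le2m),\qquad\Theta\ell_0^{\gamma-9/4}\le1.
\end{equation}
We denote by $P(t,s)$ the solution operator of the induction equation with velocity $U$.
The small constants $c,\ve_0$ are fixed below.

\begin{definition}
A \emph{task} of scale $\ell\le\ell_0$ and size $\ve\in(0,\ve_0]$ consists of a point $y$,
times $t_-\le t_0\le t_-+\ve^{1/20}\ell^2$, a divergence-free field $B_0$ with
$b=|B_0(y)|>0$, and a field $a$ supported in $\cB(y,\ell)$. We require that
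$\hat B_0=b^{-1}B_0(y+\ell\,\cdot)$ and $\hat a=(b\ell)^{-1}a(y+\ell\,\cdot)$ satisfy
\begin{gather}
[\hat B_0]_0\le\ell^{-1/4},\qquad[\hat B_0]_n\le1\ \ (1\le n\le m+1),\qquad
|\na\hat B_0|\le c\ \text{ on }\cB_\rho,\label{tB}\\
\|\hat a\|_{m+1/2}\le\ve,\qquad\|\hat a\|_{m+1}+\|\curl\hat a\|_{m+1}\le1.\label{ta}
\end{gather}
Its \emph{duration} is $\tau=\Theta\ve^{1/10}\ell^\gamma$.
\end{definition}

The next proposition realizes the effect of adding $\curl a$ at time $t_-$, up to an
error which is smooth and much smaller.

\begin{proposition}\label{Ploc}
There are $c,\ve_0,C_1>0$ such that the following holds if $\ell_0$ is small. For every
task there are a divergence-free $v\in L^\infty_tL^2_x$ and a solution $B\in C_wL^2$ of
the induction equation with velocity $U+v$ on $[t_0,t_0+\tau]$, with $B(t_0)=B_0$. The
difference $\beta(t)=B(t)-P(t,t_0)B_0$ satisfies:
\begin{enumerate}[(i)]
\item $\beta(t_0+\tau)=P(t_0+\tau,t_-)\curl a+g$, where $\hat g=b^{-1}g(y+\ell\,\cdot)$
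obeys $\|\hat g\|_{m+1}+\|\hat g\|_{H^1}\le\ve^{1+\vt}$.
\item $\sup_t\|\beta\|_{L^2}^2\le C_1b^2\ell^3$ and
$\int\|\beta\|_{H^\sigma}^2dt\le C_1b^2\ell^{3-2\sigma}\tau$. Outside $\cB(y,\rho\ell)$
one has $|\beta|\lesssim\ell^{1/4}b$.
\item Up to a null set, $[t_0,t_0+\tau]$ is divided into intervals $J$ with
$\sum|J|^{19/20}\lesssim\tau^{19/20}$. For each $J$ there are $\ell_J\le\ell$ and
$\ve_J\le\ve_0$ with $\frac14\le|J|/(\Theta\ve_J^{1/10}\ell_J^\gamma)\le1$. On $J$ we have
$v=\curl\psi$, where $\psi$ is smooth and compactly supported in the product of the
interior of $J$ and a ball of radius $\rho\ell_J$, and
\begin{gather*}
|\p_t^j\na^n\psi|\lesssim_{j,n}\ve_J|J|^{-1-j}\ell_J^{2-n},\qquad
[B]_n\lesssim b\,\ell_J^{-n-5/4}\ \ (n\le m+1),\\
|B|\gtrsim b\,\ell_J\ \text{ on }\cB(y,\rho\ell).
\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
We choose two ratios $r,d$ and then $c,\ve_0,\ell_0$, in this order, each much smaller
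than the preceding ones. Constants $C$ depend on none of them, $C_r$ may depend on $r$,
and $C_d$ on $r,d$. The constant $C_1$ and those implicit in $\lesssim$ may depend on all
of them except $\ell_0$.

We first prove a truncated statement by induction on $q\ge0$. In it $v$ is smooth, but
$B$ may jump at finitely many times. More precisely,
$\p_tB+\nu_2LB=\curl(U\times B+F)$ with $F=v\times B+F^{\rm jump}$, where $F^{\rm jump}$
is concentrated at these times. We require (i) and (ii), that $F$ be supported in
$\cB(y,(\rho-3)\ell)$, and the space-time mass bounds
\begin{equation}\label{mass}
\|F\|\le C_1\ve^{1-\vt}b\ell^4,\qquad\|F^{\rm jump}\|\le2^{-q}C_1\ve^{1-\vt}b\ell^4.
\end{equation}

\smallskip\noindent{\bf Step 0: normalization.}
Rescale as in the definition of a task, drop the hats, and rotate so that $B_0(0)=e_3$.
Put $\eta=\ell^{1/4}$ and use $2\ve^{1/20}\ell^2$ as the unit of time. By \eqref{U},
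$[t_-,t_0+\tau]$ then has length at most $1$. The new background velocity $V$ and
resistivity $\delta$ satisfy
\[
\|V\|_{2m}\le C\eta^2,\qquad\delta\le2\ve^{4\vt}\eta^2.
\]
We will use two consequences repeatedly.
\begin{enumerate}[(a)]
\item By Lemma \ref{Lfar}, a source in $\cB_\rho$ of mass $\lesssim\ve^{1-\vt}$ has a far
part which is $\lesssim\eta\ve^{1+\vt}$ in $H^{m+3}$. In particular, \eqref{mass} implies
the last bound in (ii).
\item Suppose $\int\|v\|_{m+2}dt\le C_r$. By \eqref{mp}, the solution with velocity $V+v$
and datum $f$ differs from the push-forward of $f$ under the flow of $v$ by at most
$C_r\eta^2\|f\|_3$ in $\|\cdot\|_1$.
\end{enumerate}
The free evolution $B^0(t)=P(t,t_0)B_0$ satisfies $[B^0]_n\le2$ for $1\le n\le m+1$, and
$|B^0-e_3|+|\na B^0|\le Cc$ on $\cB_\rho$.

For $q=0$, take $v=0$ and let $B$ jump at $t_0$ by the near part of $P(t_0,t_-)\curl a$.
By (a) and Lemma \ref{Lpot}, all requirements hold.

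Now let $q\ge1$. We use three smooth flows and finitely many \emph{subtasks}, carried out
one after another. The subtasks are handled by the statement for $q-1$. By (i), each of
them adds the curl of its potential, and a small error, to the free evolution. Step 5
shows that their durations add up to at most $\tau/4$. The three flows share the
remaining time equally. On each of their intervals, $\varphi(t)\ge0$ denotes a rescaled
copy of a fixed bump function, with integral $1$.

\smallskip\noindent{\bf Step 1: reduction to three slabs.}
Put
\[
K=1\ \text{ if }\ve\le r^3\ve_0,\qquad K=r^{-7/8}\ \text{ otherwise}.
\]
Let $a^d$ be a mollification of $a$ at scale $d$, with a kernel whose moments of orders
$1,\dots,m$ vanish. Then $\|a^d\|_{m+2}\le Cd^{-2}\ve$ and
$[\curl(a-a^d)]_0\le Cd^{m-1}\ve$. Write
$\int_\R a^d\,dx_3=\sum_ih_i(x')\mathbf n_i$, so that $\|h_i\|_{m+1/2}\le C\ve$. Fix
$\zeta\in C_c^\infty(-1,1)$ with integral $1$, and define
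\[
p_i=h_i(x')\,\frac Kr\,\zeta\Big(\frac Kr\,\mathbf n_i\cdot(x-z_i)\Big)\mathbf n_i,\qquad
\xi=\int_{-\infty}^{x_3}\curl\Big(a^d-\sum_ip_i\Big)ds.
\]
The field $a^d-\sum p_i$ has zero integral on every vertical line, hence so does its
curl. Therefore $\xi$ is supported in $\cB_{7\rho_1}$. It is divergence-free, with
$\|\xi\|_{m+1}\le C_rd^{-2}\ve$ and $\|\xi\|_n\le C_{d,n}\ve$ for all $n$.

The first flow is $v=\varphi(t)\xi$. During it, $\beta$ solves the induction equation
with velocity $V+v$ and source $B^0\cdot\na v-v\cdot\na B^0$. At its final time $t_1$,
\eqref{mp} gives
\begin{equation}\label{s1}
\|\beta(t_1)\|_m\le C_rd^{-2}\ve,\qquad
[\beta(t_1)-\p_3\xi]_0\le C_d(c+\ve+\eta)\ve\le C_dc\ve.
\end{equation}
Since $|B|\le2$ on $\supp v$, applying \eqref{mp} to $B$ itself gives $[B]_n\le3$ for
$1\le n\le m+1$.

\smallskip\noindent{\bf Step 2: squeezing.}
The second flow is $v=\varphi(t)(\log K)Y$. By \eqref{mp}, $[\beta]_0\le CK^{21/20}$, so
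the same bound holds for $|B|$ on $\supp v$. Induction on $n$ in \eqref{mp} then gives
\begin{equation}\label{s2}
[B]_n\le CK^{21(n+1)/20},\qquad1\le n\le m+1.
\end{equation}
The flow of $v$ carries the $1$-form $p_i$ to
\[
\wt p_i=h_i(K^{1/2}x')\,r^{-1}\zeta\big(r^{-1}\mathbf n_i\cdot(x-z_i)\big)\mathbf n_i,
\]
and hence carries $\curl p_i$ to $\curl\wt p_i$. Note that $r\le K^{-1/2}$. A partition
of unity at scale $r$ thus splits $\sum\wt p_i$ into at most $C/(Kr^2)$ pieces. When
rescaled with length $r$ and field strength comparable to $K$, each piece is at most
$C\ve/(Kr^2)$ in the first norm of \eqref{ta}, and at most $C_d\ve\le1$ in the second.

If $K=1$, we use these pieces as potentials of subtasks of size $Cr^{-2}\ve\le\ve_0$. If
$K>1$, we divide each piece into $\lceil C/(Kr^2)\rceil$ equal parts and obtain subtasks
of size $\ve$. For each of them, $t_-$ is its own starting time.

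We must check \eqref{tB} when a subtask starts. The earlier subtasks have contributed at
most $C_d\ve$ in $\|\cdot\|_{m+1}$. By (b), the current field is within $C_d(\ve+\eta)$
of the push-forward of $B_0$ in $\|\cdot\|_1$. The ball of radius $\rho r$ about the
centre of the subtask stays in some $\cB(z_i,5)$ under the backward flow. On this ball
the push-forward is therefore $M_iB_0(z_i+M_i^{-1}(x-z_i))$. By \eqref{Mi}, the field
strength of the subtask is $K(1+O(c))$, and its rescaled gradient on this ball is at most
$CrK^{1/2}c\le c$. By \eqref{s2}, its rescaled derivatives on the whole torus are at most
\[
CrK^{11/10}\big(rK^{21/20}\big)^{n-1}\le1,\qquad1\le n\le m+1.
\]
Finally, its rescaled supremum is at most $4/\eta\le(r\ell)^{-1/4}$. So \eqref{tB} holds.

\smallskip\noindent{\bf Step 3: undoing the squeezing.}
The third flow is $v=-\varphi(t)(\log K)Y$, and it ends at a time $t_2$. Define the
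discrepancy $D(t)=\beta(t)-P(t,t_-)\curl a$. We claim that
\begin{equation}\label{s3}
[D(t_2)]_0\le Cd^{m-1}\ve,\qquad\|D(t_2)\|_{m-1/2}\le C_rd^{-2}\ve,\qquad
\|D(t_2)\|_{m+1}\le C_r.
\end{equation}
Let $\wt P$ be the solution operator from $t_1$ to $t_2$ with the second and third flows,
but without the subtasks. By linearity, $B(t_2)$ is the sum of three terms.

The first is $\wt PB(t_1)$. If $K=1$, then $\wt P=P(t_2,t_1)$. If $K>1$, the two flows
cancel. By (b) and \eqref{mp}, $(\wt P-P)B(t_1)$ is then at most $C_r\eta$ in
$\|\cdot\|_1$ and $C_r$ in $\|\cdot\|_{m+1}$. By interpolation it is at most
$C_r\eta^{1/m}\le c\ve$ in $\|\cdot\|_m$, because $\ve>r^3\ve_0$.

The second comes from the potentials of the subtasks. It is at most $C_r\ve$ in
$\|\cdot\|_{m-1/2}$ and $C_d\ve$ in $\|\cdot\|_{m+1}$. By (b), it differs from
$\sum\curl p_i$ by at most $C_d\eta^2\ve$ in $L^\infty$.

The third comes from their errors, and is at most $C_r\ve^{1+\vt}\le c\ve$ in
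$\|\cdot\|_{m+1}$.

Moreover, $[P(t_2,t_-)\curl a-\curl a]_0\le C\eta^2\ve$. Since
$\p_3\xi+\sum\curl p_i=\curl a^d$, the claim follows from \eqref{s1} and the choice of $c$.

\smallskip\noindent{\bf Step 4: two rounds of correction.}
The field $D$ is generated by $F$ and by the source $-a$ at time $t_-$. So far these are
supported in $\cB_{7\rho_1}$. The three flows contribute mass $\lesssim\ve$, where we use
$\ve>r^3\ve_0$ if $K>1$. The subtasks contribute $\lesssim\ve^{1-\vt}$. By (a), the far
part of $D(t_2)$ is $\lesssim\eta\ve^{1+\vt}$. Hence the near part satisfies \eqref{s3}.

Write the near part as $-\curl a'$ by Lemma \ref{Lpot}, and split $a'$ at scale $d$ into
at most $Cd^{-3}$ pieces. After rescaling, their first norms in \eqref{ta} are at most
\[
Cd^{-1}\big([a']_0+d^{m+1/2}\|a'\|_{m+1/2}\big)\le d^{m-3}\ve.
\]
In the same way, their second norms are at most $d^{m-3}$. We carry them out as subtasks
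of size $d^{m-3}\ve$, all with $t_-=t_2$. Apart from their errors, they cancel the
evolution of the near part exactly. Thus, at the time $t_3$ when they end,
$\|D(t_3)\|_{m+1}\le C_d\ve^{1+\vt}$.

We repeat this for $D(t_3)$, using subtasks of size $C_d\ve^{1+\vt}\le d^{m-3}\ve$ with
$t_-=t_3$. What remains consists of the evolved far part of $D(t_3)$ and the errors of
these last subtasks. Therefore
\[
\|g\|_{m+1}+\|g\|_{H^1}\le O(\eta\ve^{1+\vt})+C_d\ve^{(1+\vt)^2}\le\ve^{1+\vt},
\]
which is (i). All sources lie in $\cB_{7\rho_1+8}$.

Again the subtasks are admissible. When one starts, the field is within $C_d(\ve+\eta)$
of $B_0$ in $\|\cdot\|_1$. Its derivatives of orders $1,\dots,m+1$, rescaled by $d$, are
at most $C_rd+Cd^{-3}d^{m-3}\le1/2$. This gives \eqref{tB}. The sizes $\ve_j$ are at
least $\ve^2$, so in the original variables the delay is at most
$\tau\le\ve^{1/10}\ell^{9/4}\le\ve_j^{1/20}(d\ell)^2$.

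\smallskip\noindent{\bf Step 5: counting.}
Return to the original variables, and index the subtasks by $j$. They satisfy
$b_j\ge b/2$ and the following upper bounds.
\[
\begin{array}{l|cccc}
&\text{number}&\ell_j/\ell&\ve_j/\ve&b_j/b\\\hline
\text{Step 2},\ K=1&Cr^{-2}&r&Cr^{-2}&2\\
\text{Step 2},\ K>1&Cr^{-9/4}&r&1&2r^{-7/8}\\
\text{Step 4}&Cd^{-3}&d&d^{m-3}&2
\end{array}
\]
For small $r$ and $d$, each of the quantities
\begin{equation}\label{count}
\sum_j\Big(\frac{\tau_j}\tau\Big)^{19/20},\qquad
\sum_j\frac{b_j^2\ell_j^{3-2\sigma}\tau_j}{b^2\ell^{3-2\sigma}\tau},\qquad
\sum_j\frac{\ve_j^{1-\vt}b_j\ell_j^4}{\ve^{1-\vt}b\ell^4},\qquad
\max_j\frac{b_j^2\ell_j^3}{b^2\ell^3}
\end{equation}
is at most $1/4$. Indeed, up to a factor $C$, the first row contributes at most
$r^{0.09}$, $r$, $r^{2\vt}$, $r^3$. The second contributes at most $r^{0.03}$,
$r^{\gamma-1-2\sigma}$, $r^{7/8}$, $r^{5/4}$, and the third at most $d$. All these
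exponents are positive by \eqref{par}.

The third bound gives \eqref{mass} for large $C_1$. Outside the subtasks and at their
endpoints, the rescaled $\beta$ is bounded in $H^1$ by $C_d$. During a subtask starting
at $s_j$ we have $\beta=\beta_j+P(t,s_j)\beta(s_j)$. Hence
\[
\int\|\beta\|_{H^\sigma}^2\,dt\le2C_1\sum_jb_j^2\ell_j^{3-2\sigma}\tau_j
+C_db^2\ell^{3-2\sigma}\tau\le C_1b^2\ell^{3-2\sigma}\tau.
\]
The $L^2$ bound follows in the same way from the fourth bound. This closes the induction.

\smallskip\noindent{\bf Step 6: passage to the limit.}
By adding subtasks with zero potential, we arrange that the numbers, sizes and time
intervals of all subtasks are independent of $q$. Let $J$ range over the intervals of the
three flows, in all generations, and let $\ell_J,\ve_J$ belong to the corresponding task.
By the first bound in \eqref{count}, these intervals have full measure and
$\sum|J|^{19/20}\le4\tau^{19/20}$.

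For each $J$, the upper bounds in (iii) hold for all large $q$ by Steps 1--3, since
$b_j\ell_j\le b\ell$. For the lower bound, (b) shows that $|B|\ge b/C_r$ on
$\cB(y,\rho\ell)$ outside the subtasks and at their endpoints. By the last bound in (ii),
half of this lower bound persists during a subtask outside the ball of that subtask.
Inside that ball we repeat the argument, using $b_j\ge b/2$.

By (iii), $\|v\|_{L^2}^2\lesssim\Theta^{-2}\ell_J^{5-2\gamma}\le\Theta^{-2}$. A diagonal
subsequence of $(v,B)$ converges uniformly on every $J$, and hence in $L^2_{t,x}$. The
final values converge uniformly, and the jumps disappear by \eqref{mass}. The limit has
all the stated properties.
\end{proof}

\section{Magnetic correctors}\label{Scor}

We now remove a small error on the whole torus exactly. No condition on its helicity is
needed.

\begin{proposition}\label{Pcor}
Let $\la$ be large and $0<\Theta\le\la$. Let $U,B_0,D$ be divergence-free, with $D$
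mean-free, and assume
\begin{gather*}
[U]_n\le\la^{n+1}\ \ (n\le2m),\qquad[B_0]_n\le\la^{n+1}\ \ (n\le m+1),\qquad
|B_0|\ge\la^{-1},\\
[D]_0\le\la^{-n_0},\qquad[D]_{m+1}\le\la^{m+2}.
\end{gather*}
Then there are $\tau\le\Theta\la^{-900}$, a mean-free and divergence-free $v$, and a
solution $B$ of the induction equation with velocity $U+v$ such that
\[
B(t_0)=B_0,\qquad B(t_0+\tau)=P(t_0+\tau,t_0)(B_0+D).
\]
They satisfy
\begin{gather}
\|B-B_0\|_{L^2}\lesssim\la^{-14},\qquad\|v\|_{L^1}\lesssim\Theta^{-1}\la^{-15},\qquad
\|v\|_{L^2}^2+\|\cR\p_tv\|_{L^1}\lesssim\Theta^{-2},\label{c1}\\
\int_{t_0}^{t_0+\tau}\|U+v\|_{H^{1/20}}^2+\|B\|_{H^\sigma}^2\,dt
\le(1+\Theta^{-2})\la^{-800}.\label{c2}
\end{gather}
Up to a null set, the time interval is divided into intervals $J$ with
$\sum|J|^{19/20}\le\la^{-900}$. On each $J$, $v$ vanishes near the endpoints, and
\begin{equation}\label{c3}
|\p_{t,x}^nv|\lesssim_n|J|^{-n-1},\qquad[B]_n\le|J|^{-n-1}\ \ (n\le m+1),\qquad|B|\ge|J|.
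\end{equation}
\end{proposition}

\begin{proof}
Put $\ell=\ell_0=\la^{-10}$, so that \eqref{U} holds. Let
$\|f\|_*=\sum_{n\le m+1}\ell^n[f]_n$ and $\ve_j=\la^{14-n_0-j}$ for $j\ge1$. We proceed in
rounds. Suppose that, at the time $s_j$ when round $j$ starts, the field
$D_j=P(s_j,t_0)(B_0+D)-B(s_j)$ satisfies $\|D_j\|_*\le\la^{-12}\ve_j$. This holds for
$j=1$.

The potential $\curl(-\Delta)^{-1}D_j$ is $\lesssim\la^{-12}\ve_j$ in $\|\cdot\|_*$. Split
it at scale $\ell$ into $O(\la^{30})$ pieces. Apply Proposition \ref{Ploc} to them
successively, with size $\ve_j$ and $t_-=s_j$.

When one of these tasks starts, the field is within $O(\la^{31}\ve_1)$ of $P(t,t_0)B_0$
in $\|\cdot\|_*$. Thus $b\in[\frac1{2\la},2\la]$, the rescaled supremum is at most
$4\la^2\le\ell^{-1/4}$, and the rescaled derivatives are $O(\la^{-7})$. Both norms in
\eqref{ta} are $\lesssim\la^{-1}\ve_j$. The round lasts
$O(\la^{30}\Theta\ve_j^{1/10}\ell^\gamma)\le\ve_j^{1/20}\ell^2$. So the tasks are
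admissible. Only their errors are left, and
\[
\|D_{j+1}\|_*\lesssim\la^{31}\ve_j^{1+\vt}\ll\la^{-12}\ve_{j+1}.
\]
The durations are summable, so the exact final value is reached in finite time. Summing
over the tasks gives the bounds on $\tau$ and $\sum|J|^{19/20}$.

The remaining bounds follow from (ii) and (iii) of Proposition \ref{Ploc}, since
$|J|\le\ell_J^2$. In particular,
$\int\|v\|_{H^{1/20}}^2\lesssim\Theta^{-2}\sum|J|\ell_J^{-1/10}
\le\Theta^{-2}\sum|J|^{19/20}$. For the time derivative, choose $p>1$ with
$2+3/p\ge2\gamma$. As $\cR\curl$ is bounded on $L^p$,
\[
\|\cR\p_tv\|_{L^1}\lesssim\|\p_t\psi\|_{L^p}\lesssim\ve_J|J|^{-2}\ell_J^{2+3/p}
\lesssim\Theta^{-2}.
\]
Since $v$ is a sum of terms compactly supported in the intervals $J$, this also bounds
its distributional time derivative.
\end{proof}

\section{Velocity perturbations and Reynolds stress}\label{Svel}

Set
\[
N=300n_0,\qquad\kappa=(4000N^3)^{-1},\qquad\al_*=\kappa/(2000N^3).
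\]
Let $\Sigma_j(R)$ be the sum of the $j$ smallest eigenvalues of $R$, with $\Sigma_0=0$.
The following proposition removes the largest eigenvalue.

\begin{proposition}\label{Pstep}
Let $(u,B,R)$ be a $\la$-block on $I$, with $\la$ large and $|I|\ge\la^{-1}$. Assume
$R\ge\varpi\Id$, where $\la^{-1}\le\varpi\le1$. Then there is a subsolution $(u',B',R')$
on $I$, with the same endpoint values and total energy, such that:
\begin{enumerate}[(i)]
\item It consists of finitely many \emph{regular} blocks with parameter $\la^N$, and of
\emph{exceptional} blocks $J$ with parameters $|J|^{-10}\ge\la$ and
$\sum|J|^{19/20}\le\la^{-2}|I|$.
\item $R'\ge\frac12\varpi\Id$ and $\|B'-B\|_{L^2}\le\la^{-2}$. The quantity $\cN(I)$
increases by at most $C\la^{N\al_*}\int_I\int\tr R$.
\item For $j=0,1,2$, the integral of $\Sigma_{j+1}(R')$ over the regular blocks is at
most $\int_I\int\Sigma_j(R)+C\varpi|I|$.
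\end{enumerate}
\end{proposition}

Its proof occupies the next three subsections.

\subsection{Waves aligned with the field}

The induction equation and \eqref{block} give $|\p_{t,x}^nB|\lesssim\la^{2n+1}$ for
$n\le m/2$. Mollify $u,B$ in space and time at scale $\la^{-4}$, with a kernel whose
moments of orders $1,\dots,m$ vanish. Away from the ends of $I$ we obtain $\bar u,\bar B$
with
\begin{equation}\label{moll}
\|u-\bar u\|_1+\|B-\bar B\|_1\lesssim\la^{5-m},\qquad
|\p_{t,x}^n(\bar u,\bar B)|\lesssim_n\la^{4n-1}\quad(n\ge1).
\end{equation}
Leave unchanged two end intervals of lengths between $\la^{-4}$ and $2\la^{-4}$. Divide
the rest of $I$ into \emph{cells} of length $\la^{-30}$. We treat each cell separately.

Divide $\T^3$ into cubes of side comparable to $\la^{-10}$, and let $Q$ range over their
products with the cell. A subscript $Q$ on $t,x,\bar u,\bar B,R$ denotes the value at the
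centre of $Q$. Let $\cS(M)$ be the class of functions with
\[
|\na^j\p_t^lf|\lesssim_{j,l}M\la^{13j+33l}\quad\text{for all }j,l\ge0.
\]
Choose cut-offs $0\le\chi_Q\le1$ in $\cS(1)$, compactly supported in $Q$. We take them
equal to $1$ outside a proportion $O(\la^{-3})$ of $Q$, and equal to $0$ during the last
$\la^{-33}$ units of time of the cell.

Let $X_Q$ be the vector such that subtracting $X_Q\otimes X_Q$ from $R_Q$ lowers the
largest eigenvalue to $\varpi$ and keeps the other two. Then $|X_Q|\le\la^{1/2}$. Choose a
unit vector $\omega_Q$ orthogonal to $X_Q$ and $\bar B_Q$. At each time, define the phase
$\Phi_Q$ near $Q$ by
\[
\bar B\cdot\na\Phi_Q=0,\qquad
\Phi_Q=\omega_Q\cdot(x-x_Q)+(\la^{-3}-\omega_Q\cdot\bar u_Q)(t-t_Q)
\ \text{ on }x_Q+\bar B_Q^\perp.
\]
We drop the subscript where possible. In the variables $\la^{10}(t,x)$, the field
$\bar B/|\bar B_Q|$ is constant up to $O(\la^{-6})$ in every $C^n$. The method of
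characteristics therefore gives
\begin{equation}\label{phase}
\na\Phi-\omega\in\cS(\la^{-6}),\qquad D_t\Phi-\la^{-3}\in\cS(\la^{-5}),\qquad
D_t:=\p_t+\bar u\cdot\na.
\end{equation}

Let $k=\la^{30n_0}$. Denote by $\cW(M)$ the class of real fields
$\sum_Q\sum_{n\ne0}f_{Q,n}e^{ink\Phi_Q}$ with boundedly many harmonics $n$, where
$f_{Q,n}\in\cS(M)$ is supported in $\supp\chi_Q$. The velocity perturbation is
\[
w=\frac{\sqrt2}k\curl\sum_Q\chi\sin(k\Phi)\,X\times\omega=W\cos(k\Phi)+w^{(c)},
\qquad W=\sqrt2\,\chi\,\na\Phi\times(X\times\omega).
\]
It satisfies
\begin{equation}\label{W}
W\cdot\na\Phi=0,\qquad\tfrac12W\otimes W=\chi^2X\otimes X+O(\la^{-5}),\qquad
w^{(c)}\in\cW(\la^{14}/k).
\end{equation}

\subsection{The magnetic response}

Set $\mathcal Pa=\p_ta+\nu_2La-(\bar u+w)\times\curl a$. We write $f\equiv g$ if
$[\curl(f-g)]_0\lesssim\la^{-m}$.

\begin{lemma}\label{Lwkb}
There are $a^{\rm osc}\in\cW(\la^{18}/k^2)$ and $a^{\rm slow}\in\cS(\la^{15}/k)$,
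vanishing at the start of the cell, such that $a=a^{\rm osc}+a^{\rm slow}$ satisfies
$\mathcal Pa\equiv w\times\bar B$.
\end{lemma}

\begin{proof}
We use two facts. First, an element of $\cW(M)$ whose coefficients are parallel to
$\na\Phi$ differs by a gradient from an element of $\cW(\la^{13}M/k)$, because
\[
ink\,f\,\na\Phi\,e^{ink\Phi}=\na(fe^{ink\Phi})-\na f\,e^{ink\Phi}.
\]
Second, for a real phase without critical points, $e^{-ik\Phi}L(fe^{ik\Phi})$ has a full
asymptotic expansion $\sum_jk^{2\al_2-j}L_jf$ \cite[Chapter VIII, \S7]{Tay81}. Here the
$L_j$ are differential operators and $L_0=|\na\Phi|^{2\al_2}$. The singularity of the
symbol at the origin is negligible by non-stationary phase. We apply the expansion in
the variable $\la^{13}x$, in which $\na\Phi$ and $f/M$ have bounded derivatives. For
$M\le1$ this gives
\[
L\sum f_ne^{ink\Phi}\equiv\sum|nk\na\Phi|^{2\al_2}f_ne^{ink\Phi}
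+\cW(k^{2\al_2-1}\la^{13}M).
\]

Both $W$ and $\bar B$ are orthogonal to $\na\Phi$. By the first fact,
$w\times\bar B\equiv\cW(\la^{15}/k)$. Now let $e=\sum e_ne^{ink\Phi}\in\cW(M)$ with
$M\le1$, and put
\[
a_1=\sum\frac{e_n\,e^{ink\Phi}}{ink\,D_t\Phi+\nu_2|nk\na\Phi|^{2\al_2}}.
\]
By \eqref{phase}, the denominators are comparable in modulus to
$k\la^{-3}+\nu_2k^{2\al_2}$. Hence $a_1\in\cW(\la^3M/k)$. Since
$-\bar u\times\curl a_1\equiv\bar u\cdot\na a_1+(\na\bar u)^\top a_1$, we get
\[
\p_ta_1+\nu_2La_1-\bar u\times\curl a_1\equiv e+\cW(\la^{36}M/k).
\]
The leading part of $\curl a_1$ lies in $\cW(\la^3M)$ and is orthogonal to $\na\Phi$. By
the first fact again,
\[
w\times\curl a_1\equiv\cW(\la^{17}M/k)+e_0,
\]
where $e_0\in\cS(\la^4M)$ is the zero harmonic. Solve
$D_ta_0+(\na\bar u)^\top a_0+\nu_2La_0=e_0$ with zero initial value. The cell has length
$\la^{-30}$, so the maximum principle and the equation give $a_0\in\cS(\la^{-26}M)$. Then
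$w\times\curl a_0\in\cW(\la^{-12}M)$. Altogether,
\[
\mathcal P(a_1+a_0)\equiv e+\cW(M/\la).
\]
We start with $M=\la^{15}/k$ and repeat this $2m$ times.
\end{proof}

Put $B^\sharp=B+\curl a$. By Lemma \ref{Lwkb} and \eqref{moll},
\begin{equation}\label{app}
[B^\sharp-B]_n\lesssim\la^{28}k^{n-1},\qquad
\big[\p_tB^\sharp+\nu_2LB^\sharp-\curl((u+w)\times B^\sharp)\big]_0\le\la^{-m/2}.
\end{equation}
We turn $B^\sharp$ into an exact solution $B'$, starting from $B'=B$. Take times $t_j$
with spacing $k^{-3}$. At each $t_j$ apply Proposition \ref{Pcor} with
\[
U=u+w,\qquad B_0=B'(t_j),\qquad D=B^\sharp(t_j)-B'(t_j),
\]
and with $k^2$ in the roles of both $\la$ and $\Theta$. Then evolve with velocity $u+w$
until $t_{j+1}$. After the correction, $B'(t)=P(t,t_j)B^\sharp(t_j)$. By \eqref{mp} and
\eqref{app}, this field satisfies $[B']_n\lesssim k^{n+1}$ and
$[B'-B^\sharp]_0\le\la^{-m/2}\le k^{-2n_0}$. So the hypotheses hold again at $t_{j+1}$.

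We stop after the first such step that begins once $w$ and $a^{\rm osc}$ have been
switched off. At its end, $D=B-B'=-P(t_{j+1},t_j)\curl a^{\rm slow}(t_j)$, so
$[D]_n\lesssim\la^{28+13n}/k$. We apply Proposition \ref{Pcor} once more, now with $U=u$
and with $\la^{14}$ in the roles of $\la$ and $\Theta$. From then on $B'=B$.

Let $v$ be the sum of all corrector velocities, and put $u'=u+w+v$. The pair $(u',B')$
solves the induction equation and equals $(u,B)$ at both ends of each cell. We call
exceptional the intervals $J$ supplied by Proposition \ref{Pcor}. The finitely many
remaining intervals are regular, and have lengths $\gtrsim k^{-3}$. Counting the
corrections, we obtain
\begin{equation}\label{exc}
\sum|J|^{19/20}\lesssim\big(k^3k^{-1800}+\la^{30}\la^{-12600}\big)|I|,\qquad
\|B'-B\|_{L^2}\le\la^{-3}.
\end{equation}
On regular intervals, $[B'-B]_0\lesssim\la^{28}/k$ and, by interpolation,
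$\|B'-B\|_{H^\sigma}\lesssim\la^{28}k^{-1/4}$.

\subsection{Estimates of the Reynolds stress}

One integration by parts writes $f\in\cW(M)$ as $\div\cW(M/k)+\cW(\la^{13}M/k)$. The
Schauder estimate in $C^{1/2}$ then gives $[\cR f]_0\lesssim\la^{13}Mk^{-1/2}$. By
\eqref{W},
\begin{align*}
\p_tw+\div(\bar u\otimes w+w\otimes\bar u)
&=\div\Big(D_t\Phi\,\frac{W\otimes\na\Phi+\na\Phi\otimes W}{|\na\Phi|^2}\cos(k\Phi)\Big)
+\cW(\la^{40}),\\
w\otimes w-\tfrac12W\otimes W&=\tfrac12W\otimes W\cos(2k\Phi)+O(\la^{15}/k),
\end{align*}
and $\div(W\otimes W\cos(2k\Phi))\in\cW(\la^{15})$. The tensor in the first line is
$O(\la^{-5/2})$ by \eqref{phase}. Also $[\cR(-\Delta)^{\al_1}w]_0\lesssim\la k^{-1/2}$,
because $w$ is the curl of an element of $\cW(\la/k)$. Using \eqref{moll}, we obtain a
symmetric $R_1$, vanishing at times when the waves are off, with $[R_1]_0\lesssim\la^{-2}$
and
\[
\p_tw+\nu_1(-\Delta)^{\al_1}w
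+\div\big(u\otimes w+w\otimes u+w\otimes w-\tfrac12W\otimes W+R_1\big)=0.
\]
The correctors and the change of the magnetic field are accounted for by
\[
R_2=-\cR\big(\p_tv+\nu_1(-\Delta)^{\al_1}v\big)-u'\otimes u'+(u+w)\otimes(u+w)
+B'\otimes B'-B\otimes B.
\]
By \eqref{c1} and \eqref{exc}, $\|R_2\|_{L^1}\lesssim\la^{-2}$. On regular intervals we
even have $[R_2]_0\lesssim\la^{-2}$. Define
\[
R'=R-\tfrac12W\otimes W+R_1+R_2+\Big(\sqrt{|R_2|^2+\la^{-4}}-\theta(t)\Big)\Id,
\]
where $\theta(t)$ is chosen so that the total energy is unchanged. Then \eqref{rel}
holds. Since $\int|u'|^2=\int|u|^2+\frac12\int|W|^2+O(\la^{-2})$, we have
$\theta=O(\la^{-2})$.

On $Q$ we have $R=R_Q+O(\la^{-9})$. Thus \eqref{W} gives
$R'\ge(\varpi-C\la^{-2})\Id\ge\frac12\varpi\Id$. On regular intervals and where
$\chi_Q=1$, we have $R'=R_Q-X_Q\otimes X_Q+O(\la^{-2})$, and hence
$\Sigma_{j+1}(R')\le\Sigma_j(R)+C\varpi$. The rest of the regular set has measure
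$O(\la^{-3}|I|)$, and $|R'|\lesssim\la$ there. This proves (iii).

The formulas above, \eqref{c3} and the induction equation show that \eqref{block} holds
with parameter $k^{10}=\la^N$ on regular intervals, and $|J|^{-10}$ on exceptional ones.
With \eqref{exc}, this proves (i).

Finally, $\|w\|_{H^{\al_*}}^2\lesssim k^{2\al_*}\int\tr R\,dx$ and
$|\langle u,w\rangle_{H^{\al_*}}|\lesssim\la^4/k$. By \eqref{c2} and the bound on
$\|B'-B\|_{H^\sigma}$, all other changes of $\cN(I)$ are at most $\la^{-2}|I|$. Since
$\int_I\int\tr R\ge\la^{-1}|I|$, this proves (ii) and Proposition \ref{Pstep}. \qed

\subsection{Proof of main iteration in Theorem \ref{Titer}}

A $\la$-block is also a $\la^{10}$-block which meets the length condition of Proposition
\ref{Pstep}. We apply that proposition three times: first to the given block, and then to
all regular blocks of the previous application. The parameters are $\la^{10}$,
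$\la^{100N}$, $\la^{1000N^2}$, and the values of $\varpi$ are $\la^{-2}$,
$\frac12\la^{-2}$, $\frac14\la^{-2}$. Only the bound on the cost needs checking.

Put $Z=\int_I\int\tr R\ge\la^{-1}|I|$. By (iii), the integral of the trace over the
regular blocks stays $\lesssim Z$, and after the third application it is
$\lesssim\la^{-2}|I|$. By (ii), $\cN(I)$ increases by at most $C\la^{\kappa/2}Z$. The
final regular blocks have weight $\la^{1000N^3\kappa}=\la^{1/4}$. On exceptional blocks,
$\int\tr R'\,dx\le2\cE_R\lesssim\la^2$, and
$\sum|J|^{1-10\kappa}\le3\la^{-20}|I|$. Therefore
\[
\sum_J\mu(J)\le\cN(I)+C\la^{\kappa/2}Z+C\la^{-7/4}|I|+C\la^{-18}|I|
\le\cN(I)+\la^\kappa Z=\mu(I).\qquad\qed
\]

\section{Proof of main theorems}\label{Smain}

\subsection{Proof of Theorem \ref{Tflex}}

Extend $\wt B$, with the same properties, to a slightly longer time interval.

\smallskip\noindent{\bf The initial subsolution.}
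Fix $\la$ large in terms of $\wt B$ and $\ve_*$. Divide time into steps of equal length
$h\le\la^{-n_0-1}$. Start from $B(0)=\wt B(0)$. At each grid time $t_j$, apply
Proposition \ref{Pcor} with $U=0$, $\Theta=h$ and $D=\wt B(t_j)-B(t_j)$. Then evolve with
zero velocity until $t_{j+1}$. This gives $B(t_{j+1})=e^{-\nu_2hL}\wt B(t_j)$, so the
hypotheses hold at every step. Moreover $\|B-\wt B\|_{L^2}\le\ve_*/3$.

Let $u$ be the resulting velocity, and put
\[
R^0=-\cR\big(\p_tu+\nu_1(-\Delta)^{\al_1}u\big)-u\otimes u+B\otimes B,\qquad
R=R^0+\Big(\sqrt{|R^0|^2+1}+\theta(t)\Big)\Id.
\]
By \eqref{c1}, we can choose $\theta\ge2$ so that $\cE_R$ equals a constant $e_0$
independent of $\nu_1,\nu_2$. By \eqref{c3}, this is a subsolution whose blocks $J$ have
parameters $C|J|^{-10}$, and we may take $C$ as large as we like. By \eqref{c2} and the
summability of $|J|^{19/20}$, its total cost is at most some $M_0\ge1$ independent of
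$\nu_1,\nu_2$. Set $\nu_*=1/M_0$.

\smallskip\noindent{\bf Iteration.}
Order the blocks in time. We construct subsolutions $(u_q,B_q,R_q)$, of total cost at
most $M_0$, with two properties. First, each $\la$-block has length at most
$2\la^{-10}$, and hence cost $O(\la^{-6})$. Second, the total energy is a constant
$e_I\le e_0$ on each block $I$, and
\begin{equation}\label{lev}
e_I-e_{I'}\ge\nu_*\sum_{I\le I''<I'}\mu(I'')\qquad\text{for }I<I'.
\end{equation}
Note that lowering the total energy, by subtracting a multiple of $\Id$ from the stress,
only lowers the cost.

For $q=0$, subdivide the blocks above to obtain the first property. Then lower the energy
on each block $I$ by $\nu_*\sum_{I''<I}\mu(I'')\le1$. This is possible since $\theta\ge2$.

To pass from $q$ to $q+1$, apply Theorem \ref{Titer} to every block, and subdivide the new
blocks. The endpoint values agree, so the pieces form a subsolution. On a new block $J$
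inside an old $\la$-block $I$, lower the energy by
$\nu_*\sum_{J'\subset I,\,J'<J}\mu(J')$. This amount is at most $\mu(I)\lesssim\la^{-6}$,
so the stress remains above $\la^{-3}\Id$. Since $\sum_{J\subset I}\mu(J)\le\mu(I)$,
\eqref{lev} is preserved.

\smallskip\noindent{\bf Passage to the limit.}
The smallest block parameter is at least cubed at each stage. Hence $B_q$ converges in
$L^\infty_tL^2_x$ to a field $B$ within $2\ve_*/3$ of $\wt B$. The bound on the cost gives
$R_q\to0$ in $L^1_{t,x}$. The sequence $u_q$ is bounded in
$L^\infty_tL^2_x\cap L^2_tH^{\al_*}_x$, and $\p_tu_q$ is bounded in $L^\infty_tH^{-3}_x$.
By the Aubin--Lions lemma, a subsequence converges in $L^2_{t,x}$ to some $u$. Thus
$(u,B)$ solves \eqref{mhd}, and we take its weakly continuous representative.

Along a further subsequence, the total energies converge to $\cE(t)$ for almost every
$t$. The costs of the individual blocks tend to zero uniformly. So \eqref{lev} and lower
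semicontinuity give
\[
\cE(t)+\nu_*\int_{t_0}^t\|u\|_{H^{\al_*}}^2+\|B\|_{H^\sigma}^2\,ds\le\cE(t_0)
\]
for almost every $t_0$ and, by weak continuity, all $t>t_0$. This implies \eqref{ei} for
these $t_0$, because $\nu_i\le\nu_*$.

Finally, fix a small $h_0>0$. By Chebyshev's inequality, one such $t_0\in(0,h_0)$
satisfies $\|(u,B)(t_0)\|_X^2\le2M_0/h_0$. We take it as the new time origin. If $h_0$ is
small in terms of $\wt B$ and $\ve_*$, then (i)--(iii) hold. \qed

\subsection{Proof of Theorem \ref{Trigid}}

Let a subscript $\ve$ denote mollification in space. Then
\[
\frac d{dt}\int A_\ve\cdot B_\ve
=2\int B_\ve\cdot(u\times B)_\ve-2\nu_2\langle A_\ve,LB_\ve\rangle.
\]
If $\al_2\ge3/4$, then $B\in L^2_tL^4_x$ and $u\times B\in L^2_tL^{4/3}_x$. If
$\al_1+\al_2\ge3/2$, then $B\in L^\infty_tL^2_x$ and $u\times B\in L^1_tL^2_x$. In both
cases the time integral of the first term tends to that of $2\int B\cdot(u\times B)=0$.
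This proves \eqref{bal}.

We have $|\langle A,LB\rangle|\le\|B\|_{\dot H^{\al_2-1/2}}^2$. So, for any exponents,
\eqref{bal}, \eqref{ei} and interpolation imply
\begin{equation}\label{rate}
|\cH(t)-\cH(0)|\le4\cE(0)\,(\nu_2t)^{\min\{1,1/(2\al_2)\}}.
\end{equation}
Along a weak ideal limit, the fields $B$ are equicontinuous in time in $H^{-3}$. They
therefore converge weakly in $L^2$ at every time. The helicity is weakly sequentially
continuous on $L^2$, so the helicity of the limit is constant. \qed

\subsection{Proof of Corollary \ref{Cor} and Theorem \ref{Tmain}}

(i) We may assume that $h$ is smooth. For large $\Lambda$, put
\[
\wt B=\Lambda\big(\cos x_3,\ \cos2x_3+f(t)\sin x_3,\ 0\big),\qquad
f=-\frac h{(2\pi)^3\Lambda^2}.
\]
Since $|f|<1$, this field has no zeros. Its potential is
$\Lambda(\frac12\sin2x_3-f\cos x_3,-\sin x_3,0)$, so its helicity is $h(t)$. The helicity
is locally Lipschitz on $L^2$. Hence Theorem \ref{Tflex}, with a small enough deviation,
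gives Leray--Hopf solutions with $|\cH-h|\le\ve_*$. By the uniform bounds and the
Aubin--Lions lemma, the data and the solutions converge strongly along a subsequence. The
equations, the energy inequality and the bound on the helicity pass to the limit.

(ii) Take two smooth profiles $h$ which vanish on $[0,T/2]$ and have final values $\pm1$.
Run the proof of Theorem \ref{Tflex} for both fields, with common constants and with
coefficients $\nu_i/\Gamma$, where $\Gamma$ is large. Every step acts on single blocks,
and the energy levels depend only on the past. Making the same choices, we obtain two
solutions which coincide on an initial interval and have final helicities close to
$\pm1$. For large $\Gamma$ both violate \eqref{rate}, and hence \eqref{bal}. The rescaled
pairs $\Gamma(u,B)(\Gamma t,x)$ are the required solutions with coefficients $\nu_i$.

Theorem \ref{Tmain} follows from Theorem \ref{Trigid} and from (i) with a non-constant
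$h$. \qed

\end{document}
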